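\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{indentfirst}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}

\title{Gaussian primes in sectors of width $X^{-5/12}$}
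\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for large $X$, every sector of the disc $|z|^2\leq X$ of
angular width at least $X^{-5/12}$ contains at least one eighth of the
expected number of Gaussian primes. Consequently there are infinitely many
primes $p=a^2+b^2$ with $0<b<p^{1/12}$, and infinitely many primes with
$\{\sqrt p\}<p^{-1/3}$. The previous exponents, due to Harman and Lewis,
were $0.381$, $0.119$ and $0.262$. The proof uses a new large values
estimate for polynomials in the angular characters $\lambda^k$, obtained by
bounding the higher additive energies of the set of large values from above
and from below. It partly replaces the unknown fourth moment of
$L(s,\lambda^k)$. A sieve then reduces the theorem to a few integrals that
can be bounded by hand.
\end{abstract}

\section{Introduction}

Hecke used his Gr\"ossencharaktere to show that the Gaussian primes are
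equidistributed in angle \cite{Hecke}. The quantitative form of his problem
asks how narrow a sector can be and still contain primes. A sector along the
real axis detects primes $a^2+b^2$ with $b$ small, so this is also a
classical approximation to Landau's problem on primes $a^2+1$.

For a nonzero ideal $\fa=(z)$ of $\mathbb Z[i]$, put
\[
\vartheta(\fa)=\frac2\pi\arg z\in\mathbb R/\mathbb Z,\qquad
\lambda(\fa)=\frac{z^4}{|z|^4}=e(\vartheta(\fa)),\qquad
L(s,\lambda^k)=\sum_{\fa}\frac{\lambda^k(\fa)}{N(\fa)^s}.
\]
For an arc $I\subset\mathbb R/\mathbb Z$, let $\pi(X;I)$ be the number of
prime ideals $\fp$ with $N(\fp)\leq X$ and $\vartheta(\fp)\in I$. Its
expected size is $|I|X/\log X$. No lower bound can hold for all arcs of
length much below $X^{-1/2}$, since the corresponding sector may contain no
lattice point.

In the 1950s Ankeny \cite{Ankeny} and Kubilius \cite{Kubilius} showed that
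the Riemann hypothesis for all $L(s,\lambda^k)$ gives infinitely many primes
$p=a^2+b^2$ with $b\ll\log p$. In 1976 Ricci proved the asymptotic formula
for $\pi(X;I)$ when $|I|\geq X^{-3/10+\epsilon}$ \cite{Ricci}. In 2001
Harman and Lewis obtained a lower bound of the expected order when
$|I|\geq X^{-0.381}$. They deduced that $b<p^{0.119}$ and
$\{\sqrt p\}<p^{-0.262}$ hold infinitely often \cite{HarmanLewis}; see also
\cite[Chapter 11]{Harman}. In 2020 Huang, Liu and Rudnick treated almost all
sectors \cite{HLR}, and in 2021 Stucky extended Ricci's theorem to short
intervals of the norm \cite{Stucky}. In 2024 J\"arviniemi and
Ter\"av\"ainen found almost primes in almost all very narrow sectors
\cite{JT}; they record the exponent of Harman and Lewis as the best known
for primes in all sectors.

In 2026 Ji evaluated the shifted second moment of $L(s,\lambda^k)$ with a
square-root error \cite{Ji}, and Gao studied non-vanishing in the same
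family \cite{Gao}. Grimmelt, Merikoski, Pandey and Pascadi found primes
$n^2+h\leq X$ for almost all $h\leq X^{2/5}$ \cite{GMPP}. A zero-free
half-plane for Dirichlet $L$-functions and certain Hecke $L$-functions of
finite order was announced in \cite{OpenAI}. The characters $\lambda^k$,
$k\neq0$, have infinite order, and we use neither that result nor its later
extensions.

The problem is harder than that of primes in short intervals because the
family $|k|\leq T$ has about $T$ members and conductor $T^2$. As stressed in
\cite{JT,Ji}, no fourth moment of Lindel\"of order is known for it. The same
disproportion weakens the Hal\'asz--Montgomery method. One critical case is
a product of four primes of equal size. To treat it, one needs to know that
a normalized polynomial over primes exceeds $1/U$ for substantially fewer
than $U^4$ values of $k$. The mean value theorem, applied to the square of
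the polynomial, stops exactly at $U^4$.

Our purpose is to pass this point for polynomials longer than $T^{2/3}$, and
to improve the theorem of Harman and Lewis. We start from the elementary
fact that also underlies the off-diagonal analysis in \cite{Ji}: a product
of two Gaussian integers is a Gaussian integer, whose imaginary part is
either $0$ or at least $1$ in absolute value. Hence not only the angles of
the primes, but also their differences, are well spaced.

Several ideas are borrowed. Bounding the additive energy of a set of large
values from above goes back to Heath-Brown \cite{HB} and is central in the
work of Guth and Maynard \cite{GM}. The opposite inequality, that a large
spectrum has large higher energies, is in the spirit of Shkredov
\cite{Shkredov}. Lemma \ref{lem:classical} is the method of Hal\'asz,
Montgomery \cite{Montgomery} and Huxley \cite{Huxley}; versions for
$\lambda^k$ appear in \cite{JT}. The comparison of a sector with the whole
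disc follows Harman \cite{Harman}. Our use of the M\"obius function
truncated at $X^{1/2}$, and our description of the loss by sets of exponent
vectors, follow Duke, Friedlander and Iwaniec \cite{DFI} and Ford and
Maynard \cite{FM}.

\begin{theorem}\label{thm:main}
There are absolute constants $\delta_0>0$ and $X_0$ such that, for every
$X\geq X_0$ and every arc $I\subset\mathbb R/\mathbb Z$ with
$|I|\geq X^{-5/12-\delta_0}$,
\begin{equation}\label{eq:main}
\pi(X;I)\geq\frac18\,\frac{|I|X}{\log X}.
\end{equation}
\end{theorem}

The theorem is unconditional. It is a lower bound and not an asymptotic
formula, and we do not compute $\delta_0$. The sectors have area slightly
below $X^{7/12}$, which is the length in Huxley's theorem on primes in short
intervals.

\begin{corollary}
There are infinitely many primes $p=a^2+b^2$ with $0<b<p^{1/12}$, and
infinitely many primes $p$ with $\{\sqrt p\}<p^{-1/3}$.
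\end{corollary}

\begin{proof}
We may assume that $\delta_0<1/100$. Take $I=(0,X^{-5/12-\delta_0})$. Inert
primes have angle $0$, so \eqref{eq:main} gives
$\gg X^{7/12-\delta_0}/\log X$ primes $p=a^2+b^2\leq X$ with $a>0$ and
$0<b\leq\frac\pi2p^{1/2}X^{-5/12-\delta_0}\leq\frac\pi2p^{1/12-\delta_0}$.
For these primes $0<\sqrt p-a\leq b^2/\sqrt p\ll p^{-1/3-2\delta_0}$.
\end{proof}

The large values estimate is as follows.

\begin{theorem}\label{thm:lv}
Let $r\geq1$ be an integer, and let $M\geq3$, $T^{1/2}\leq M\leq T$ and
$U\geq1$. Put
\[
P(k)=\frac1M\sum_{M\leq N(\fp)\leq2M}a_\fp\lambda^k(\fp),\qquad|a_\fp|\leq1,
\]
where $\fp$ runs over prime ideals of degree one. The number $R$ of integers
$|k|\leq T$ with $|P(k)|\geq1/U$ satisfies
\begin{equation}\label{eq:lv}
R\ll_r\left(\frac TM\right)^{\frac1{2r-1}}U^{3-\frac1{2r-1}}
+\frac{T}{M^2}\,U^{2r+2}.
\end{equation}
\end{theorem}

Here is an outline of the proof of Theorem \ref{thm:main}. Products of
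primes of prescribed sizes are equidistributed in our sectors unless there
is a set of frequencies $k$ on which all the corresponding polynomials are
large. The large values estimates turn the existence of such a set into a
system of linear inequalities. These inequalities are strong enough to
evaluate sums sifted up to almost $X^{1/10}$. We then count with a weight
that equals $1$ on primes and essentially vanishes on products of an even
number of primes. Only certain products of three, five or seven primes
remain, and they cost less than $87\%$ of the main term.

Section 2 records the quoted results and the lattice point estimates.
Section 3 proves Theorem \ref{thm:lv}, and Section 4 derives the linear
inequalities. Section 5 evaluates the sifted sums. Section 6 locates the
exceptional products, Section 7 gives the sieve decomposition, and Section 8
bounds the loss. Section 9 states a conjecture that would reduce it.

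\subsection{Notation and Conventions}

Gothic letters denote nonzero ideals, and $\fp,\fq$ are prime. We write
$e(x)=e^{2\pi ix}$ and $\ell(\fa)=\log N(\fa)/\log X$. We put
$\rho(\fa,\nu)=1$ if $\ell(\fp)\geq\nu$ for all $\fp\mid\fa$, and
$\rho(\fa,\nu)=0$ otherwise. The indicator functions of the primes and of
the multiples of $\fd$ are $\one_{\mathbb P}$ and $\one_\fd$.

Suppose that Theorem \ref{thm:main} is false. Then for each $n$ there are
$X\geq n$ and an arc of length at least $X^{-5/12-1/n}$ that violate
\eqref{eq:main}. Cutting this arc into equal parts, we find an open arc that
violates \eqref{eq:main} and has length between $X^{-5/12-1/n}$ and twice
this number. It therefore suffices to prove \eqref{eq:main} for all large
terms of an arbitrary sequence
\[
X\to\infty,\qquad I=(\vartheta_0,\vartheta_0+1/K),\qquad K=X^{5/12+o(1)}.
\]
We fix such a sequence, and all $o$-symbols refer to it.

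Fix $\Phi,\psi\in C_c^\infty((0,1))$ with values in $[0,1]$ and integrals at
least $0.99$. Let $\widetilde\Phi(s)=\int x^s\Phi(x)\,\dd x$ and
$\widehat\psi(y)=\int\psi(x)e(-xy)\,\dd x$. For a function $f$ on ideals,
define
\begin{align*}
\cS(f)&=\frac K{\widehat\psi(0)}\sum_\fa f(\fa)
\Phi\left(\frac{N(\fa)}X\right)
\sum_{n\in\mathbb Z}\psi\bigl(K(\vartheta(\fa)-\vartheta_0+n)\bigr),\\
\cM(f)&=\sum_\fa f(\fa)\Phi\left(\frac{N(\fa)}X\right),\qquad
\Delta(f)=\cS(f)-\cM(f),\qquad \cZ=\frac{\widetilde\Phi(0)X}{\log X}.
\end{align*}
Both $\cS$ and $\cM$ are positive functionals, and
$\cM(\one_{\mathbb P})\sim\cZ$. Since $0.13\cdot0.99^2>1/8$, our goal is
\begin{equation}\label{eq:goal}
\cS(\one_{\mathbb P})\geq(0.13+o(1))\cZ.
\end{equation}

\section{Three Basic Lemmas}

We quote two results on $L(s,\lambda^k)$, $k\neq0$. The first is the
Weyl-type bound
\begin{equation}\label{eq:weyl}
L\left(\tfrac12+it,\lambda^k\right)\ll_\epsilon(|k|+|t|)^{1/3+\epsilon};
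\end{equation}
see \cite[Chapter 2, Theorem 4]{Ricci} or \cite{Sohne}. The second is
Coleman's zero-free region \cite[Theorems 1 and 2]{Coleman}, in the form
given in \cite[Section 2]{Stucky}: with $V=|k|+|t|+16$, one has
$L(\sigma+it,\lambda^k)\neq0$ and $(L'/L)(\sigma+it,\lambda^k)\ll\log V$ for
$\sigma\geq1-c(\log V)^{-2/3}(\log\log V)^{-1/3}$. By Perron's formula, for
fixed $\delta>0$ it follows that
\begin{equation}\label{eq:pointwise}
\sum_{N(\fp)\in J}\frac{\lambda^k(\fp)}{N(\fp)^{1+it}}
\ll_\delta\exp\bigl(-(\log X)^{1/4}\bigr)
\end{equation}
whenever $J\subset[M,2M]$ is an interval, $X^\delta\leq M\leq X^2$,
$0<|k|\leq X$ and $|t|\leq X$. The same bound holds for the sum over primes
of degree one.

Call an ideal \emph{primitive} if no rational integer greater than $1$
divides it.

\begin{lemma}\label{lem:ls}
Let $G$ be a trigonometric polynomial of degree at most $T$, and let
$M\geq1$. With $\fn$ running over primitive ideals of norm at most $M$,
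\begin{align}
\sum_\fn|G(\vartheta(\fn))|&\ll(M+T)\int_0^1|G(x)|\,\dd x,\label{eq:ls1}\\
\sum_{|k|\leq T}\Bigl|\sum_\fn a_\fn\lambda^k(\fn)\Bigr|^2
&\ll(M+T)\sum_\fn|a_\fn|^2.\label{eq:ls2}
\end{align}
\end{lemma}

\begin{proof}
Generators $z,z'$ of distinct primitive ideals satisfy
$|\Im(z\overline{z'})|\geq1$. Hence the points $\vartheta(\fn)$ are
$\gg1/M$ apart. Gallagher's lemma \cite[Chapter 1]{Montgomery} bounds the
left side of \eqref{eq:ls1} by $O(M\|G\|_1+\|G'\|_1)$, and
$\|G'\|_1\ll T\|G\|_1$ by Bernstein's inequality. The second estimate is the
large sieve for these points.
\end{proof}

\begin{lemma}\label{lem:typeI}
Let $Y=\frac\pi4\widetilde\Phi(0)X$. Then
\[
\sum_{\ell(\fd)\leq\frac7{12}-\frac1{600}}
\left|\cS(\one_\fd)-\frac Y{N(\fd)}\right|\ll X^{1-1/1000},
\]
and the same holds with $\cM$ in place of $\cS$.
\end{lemma}

\begin{proof}
For $\cM$, Poisson summation shows that each term is $O(1)$. For $\cS$, put
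$F(z)=\Phi(|z|^2/X)\psi(K(\frac2\pi\arg z-\vartheta_0))$, with the branch of
the argument near $\frac\pi2\vartheta_0$. If $\fd=(d)$, then
\[
\cS(\one_\fd)=\frac K{\widehat\psi(0)}\sum_{z\in\fd}F(z)
=\frac K{\widehat\psi(0)N(\fd)}\sum_{\xi\in\mathbb Z[i]}
\widehat F\left(\frac{\xi d}{N(\fd)}\right).
\]
The term $\xi=0$ equals $Y/N(\fd)$. In coordinates rotated through
$\frac\pi2\vartheta_0$, the function $F(x_1X^{1/2},x_2X^{1/2}/K)$ has
bounded support and bounded derivatives. Thus
\[
\widehat F(w)\ll\frac XK\left(1+X^{1/2}|w_1|+X^{1/2}|w_2|/K\right)^{-5}.
\]
Restrict to $D\leq N(\fd)<2D$ and put $B=DX^{-1/2}$. Each $y=\xi d\neq0$
arises $O(|y|^\epsilon)$ times. For $l\geq0$, a rectangle centred at $0$
with sides $2^lB$ and $2^lKB$ contains $O((1+2^lB)2^lKB)$ nonzero lattice
points. So the terms $\xi\neq0$ contribute
\[
\ll X^\epsilon\frac XD(1+B)KB=X^\epsilon K(X^{1/2}+D).
\]
Summing over dyadic $D$ proves the lemma.
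\end{proof}

\begin{lemma}\label{lem:sqfree}
Fix $\delta>0$. Let $f$ be bounded and supported on ideals $\fa$ such that
$\rho(\fa,\delta)=1$ and $N(\fa)$ is not squarefree. Then $\cS(f)$ and
$\cM(f)$ are $o(\cZ)$.
\end{lemma}

\begin{proof}
Such an ideal of norm at most $X$ is divisible by one of the at most three
ideals $\fd$ of norm $p^2$, for some prime $X^{\delta/2}\leq p\leq X^{1/2}$.
Counting lattice points in a rectangle gives
$\cS(\one_\fd)\ll X/p^2+KX^{1/2}/p$, and $\cM(\one_\fd)\ll X/p^2$. Now sum
over $p$.
\end{proof}

We shall therefore ignore such ideals without further comment.

\section{Large Values of Angular Polynomials}

\begin{lemma}\label{lem:classical}
Let $C\geq1$ be fixed, let $M,T\geq2$ and $U\geq1$, and put
$A(k)=M^{-1}\sum_{N(\fn)\leq CM}a_\fn\lambda^k(\fn)$ with $|a_\fn|\leq C$.
The number $R$ of integers $|k|\leq T$ with $|A(k)|\geq1/U$ satisfies
\begin{align}
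R&\ll U^2\left(1+\frac TM\right)(\log M)^2,\label{eq:mvt}\\
R&\ll_\epsilon U^2+U^8T^{1+\epsilon}M^{-3/2}.\label{eq:halasz}
\end{align}
\end{lemma}

\begin{proof}
Write $\fn=(d)\fn_0$ with $d\geq1$ and $\fn_0$ primitive. By \eqref{eq:ls2},
the terms with a given $d$ have $\ell^2$-norm $O(d^{-1}(1+T/M)^{1/2})$ over
$|k|\leq T$. Minkowski's inequality gives \eqref{eq:mvt}.

Mellin inversion and \eqref{eq:weyl} give
$\sum_\fn\lambda^k(\fn)e^{-N(\fn)/M}\ll M^{1/2}|k|^{1/3+\epsilon}$ for
$k\neq0$. Suppose that $R_0$ of the large values lie in an interval of
length $T_0$, and choose $|c_k|=1$ with $c_kA(k)=|A(k)|$ for these $k$. By
the Cauchy--Schwarz inequality,
\[
\frac{R_0^2}{U^2}\ll\frac1M\sum_\fn e^{-N(\fn)/M}
\Bigl|\sum_kc_k\lambda^k(\fn)\Bigr|^2
\ll R_0+R_0^2M^{-1/2}T_0^{1/3}T^\epsilon.
\]
If $T_0=cM^{3/2}U^{-6}T^{-3\epsilon}$ with $c$ small, then $R_0\ll U^2$.
Covering $[-T,T]$ by $O(1+T/T_0)$ such intervals gives \eqref{eq:halasz}.
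\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lv}]
Let $W$ be the set of large values. We may assume that $R\geq U^2$, since
otherwise \eqref{eq:lv} is trivial. Put
\[
F(x)=\sum_{k\in W}e(kx),\qquad E_m=\int_0^1|F(x)|^m\,\dd x.
\]

We first bound $E_{2r}$ from below. Choose $|c_k|=1$ with
$c_kP(k)=|P(k)|$, and put $F_c(x)=\sum_{k\in W}c_ke(kx)$. Then
$R/U\leq M^{-1}\sum_\fp|F_c(\vartheta(\fp))|$. Expanding the even power
shows that $\int_0^1|F_c|^{2r}\leq E_{2r}$. The $\fp$ are primitive, so
H\"older's inequality and \eqref{eq:ls1} give
\begin{equation}\label{eq:lower}
\left(\frac RU\right)^{2r}\ll\frac1M\sum_\fp|F_c(\vartheta(\fp))|^{2r}
\ll\frac TME_{2r}.
\end{equation}

For the upper bound, let $2\leq l\leq r$ and write
$G=F^l\,\overline F^{\,l-1}=\sum_kg(k)e(kx)$. The coefficients $g(k)$ are
nonnegative, and $\sum_{k\in W}g(k)=E_{2l}$. Hence
\[
\frac{E_{2l}}{U^2}\leq\sum_kg(k)|P(k)|^2
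\leq\frac1{M^2}\sum_{\fp,\fq}\bigl|G(\vartheta(\fp\overline\fq))\bigr|.
\]
The terms $\fp=\fq$ contribute $O(R^{2l-1}/M)$. If $\fp\neq\fq$, then
$\fp\overline\fq$ is primitive of norm at most $4M^2$, and each ideal arises
from at most two pairs. Since $T\leq M^2$, \eqref{eq:ls1} shows that these
terms contribute $O(E_{2l-1})$. As $E_{2l-1}\leq(E_{2l}E_{2l-2})^{1/2}$, we
obtain
\[
E_{2l}\ll U^4E_{2l-2}+\frac{U^2R^{2l-1}}M.
\]
Starting from $E_2=R$ and using $U^4\leq R^2$, we find by induction that
\begin{equation}\label{eq:upper}
E_{2r}\ll U^{4r-4}R+\frac{U^2R^{2r-1}}M.
\end{equation}
By \eqref{eq:lower} and \eqref{eq:upper}, either
$R^{2r-1}\ll(T/M)U^{6r-4}$ or $R\ll TM^{-2}U^{2r+2}$.
\end{proof}

\section{Estimates for $\Delta$ on Products of Primes}

For $\cR\subset(0,\infty)^j$, let $f_\cR(\fa)$ be the number of tuples
$(\fp_1,\dots,\fp_j)$ of primes of degree one with product $\fa$ and
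$(\ell(\fp_1),\dots,\ell(\fp_j))\in\cR$. A \emph{polytope} is a bounded
subset of $[\delta,\infty)^j$, for some $\delta>0$, defined by finitely many
strict or weak linear inequalities. Let $\Sigma_j$ be the set of
$\alpha\in(0,\infty)^j$ with $\alpha_1+\dots+\alpha_j=1$. A polytope is
\emph{transversal} if none of its defining hyperplanes contains $\Sigma_j$.
For such a polytope and $j\geq2$, the prime ideal theorem gives
\begin{equation}\label{eq:pnt}
\cM(f_\cR)=\left(\int_{\cR\cap\Sigma_j}
\frac{\dd\alpha_2\cdots\dd\alpha_j}{\alpha_1\cdots\alpha_j}+o(1)\right)\cZ.
\end{equation}

A point $\alpha\in\Sigma_j$ is \emph{regular} if it has a neighbourhood in
$\mathbb R^j$ such that $\Delta(f_{\mathcal Q})=o(\cZ)$ for every product of
intervals $\mathcal Q$ inside it. Otherwise it is \emph{exceptional}. The
regular points form an open subset of $\Sigma_j$.

\begin{lemma}\label{lem:polytope}
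Let $j\geq2$. If $\cR$ is a transversal polytope whose closure contains no
exceptional point, then $\Delta(f_\cR)=o(\cZ)$.
\end{lemma}

\begin{proof}
Partition $\mathbb R^j$ into half-open cubes of side $\eta$. For large $X$
only cubes whose closures meet $\Sigma_j$ contribute. If $\eta$ is small,
compactness shows that $\Delta(f_{\mathcal Q})=o(\cZ)$ for each such cube
$\mathcal Q$ that meets $\overline\cR$. By positivity and \eqref{eq:pnt},
the cubes meeting the boundary of $\cR$ contribute $O(\eta\cZ)+o(\cZ)$ to
both $\cS$ and $\cM$. Let $\eta\to0$.
\end{proof}

Given vectors $\alpha$ and $u$, a \emph{combination} is a formal sum
$x=\sum n_i\alpha_i$ with integers $n_i\geq0$. We write $u(x)=\sum n_iu_i$,
and call this the \emph{share} of $x$.

\begin{proposition}\label{prop:shares}
If $\alpha\in\Sigma_j$ is exceptional, then there are $u_1,\dots,u_j\geq0$
with $u_1+\dots+u_j\leq1$ such that, for every combination $x$ and every $i$,
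\begin{align}
x\geq\tfrac5{12}&\ \Longrightarrow\ u(x)\geq\tfrac12,\label{eq:P1}\\
\tfrac5{18}<x\leq\tfrac5{12}&\ \Longrightarrow\ u(x)\geq\frac x{5-10x},
\label{eq:P2}\\
\alpha_i>\tfrac5{18}&\ \Longrightarrow\ u_i>\tfrac14.\label{eq:P3}
\end{align}
\end{proposition}

\begin{proof}
Along a subsequence there are boxes $\mathcal Q$ shrinking to $\alpha$ with
$|\Delta(f_{\mathcal Q})|\geq X(\log X)^{-2}$. Splitting dyadically, we find
intervals $J_i\subset[M_i,2M_i]$ with $M_i=X^{\alpha_i+o(1)}$ such that
$|\Delta(f)|\gg X(\log X)^{-j-2}$, where $f$ counts the factorizations into
primes of degree one with $N(\fp_i)\in J_i$. Let
$P_i(k,t)=\sum_{N(\fp)\in J_i}\lambda^k(\fp)N(\fp)^{-1-it}$, summed over
primes of degree one. Fourier expansion and Mellin inversion give
\[
\Delta(f)=\frac X{2\pi\widehat\psi(0)}\sum_{k\neq0}
\widehat\psi\left(\frac kK\right)e(-k\vartheta_0)
\int_{\mathbb R}\widetilde\Phi(it)X^{it}\prod_{i=1}^jP_i(k,t)\,\dd t.
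\]
By rapid decay, we may restrict to $|t|\leq X$ and $|k|\leq T$ with an error
$O(1)$, for a suitable $T=X^{5/12+o(1)}$. So for some $t$ we have
$\sum_{0<|k|\leq T}\prod_i|P_i(k,t)|\gg(\log X)^{-j-2}$. The $k$ for which
some $|P_i|<1/X$ are negligible. The pigeonhole principle now gives numbers
$U_i\leq X$ and a set of $R$ integers $0<|k|\leq T$ on which
$1/U_i\leq|P_i(k,t)|\leq2/U_i$ for all $i$, with
\[
R\gg(\log X)^{-2j-2}U_1\cdots U_j.
\]
By \eqref{eq:pointwise}, $\log U_i\gg(\log X)^{1/4}$, and hence
$\log\log X=o(\log R)$. After passing to a subsequence, the limits
$u_i=\lim\log U_i/\log R$ exist and have sum at most $1$.

Let $x=\sum n_i\alpha_i$. Lemma \ref{lem:classical} applies to
$\prod P_i^{n_i}$, with $M=\prod M_i^{n_i}=X^{x+o(1)}$ and
$U=\prod U_i^{n_i}$. If $x>5/12$, then \eqref{eq:mvt} gives
$R\ll U^2(\log X)^2$, so $u(x)\geq1/2$. If $5/18<x\leq5/12$, choose $w$ with
$2(5/12-x)/x<w<1$. Taking the geometric mean of the secondary terms in
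\eqref{eq:mvt} and \eqref{eq:halasz}, with weights $1-w$ and $w$, we get
\[
R\ll\left(U^2+U^{2+6w}T^{1+\epsilon}M^{-1-w/2}\right)(\log X)^2
\ll U^{2+6w}(\log X)^2.
\]
Thus $u(x)\geq1/(2+6w)$. Letting $w$ decrease to $2(5/12-x)/x$ proves
\eqref{eq:P2}, and also the case $x=5/12$ of \eqref{eq:P1}.

For \eqref{eq:P3} we may now assume that $5/18<\alpha_i<3/8$, and that
$\log U_i/\log X$ has a limit $v$. If $v=0$, then \eqref{eq:halasz} gives
$R\ll U_i^2$, so $u_i\geq1/2$. If $v>0$, put $b=5/12-\alpha_i$, and let $r$
be the least positive integer with $2rv>b$. Then
$(2r-2)v\leq b<2\alpha_i-5/12$. Theorem \ref{thm:lv} gives
\[
\limsup\frac{\log R}{\log X}\leq\max\left(\frac{b+(6r-4)v}{2r-1},\
\frac5{12}-2\alpha_i+(2r+2)v\right)<4v,
\]
and so $u_i>1/4$.
\end{proof}

We record three consequences. Applying \eqref{eq:P1} to $n\alpha_i$ gives
\begin{equation}\label{eq:steps}
\alpha_i\geq\frac5{12n}\ \Longrightarrow\ u_i\geq\frac1{2n}
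\qquad(n=1,2,\dots);
\end{equation}
in particular every $u_i$ is positive. Since $x/(5-10x)$ is increasing,
\begin{equation}\label{eq:inverse}
u(x)\leq\tfrac13\ \Longrightarrow\ x\leq\tfrac5{13},\qquad
u(x)\leq\tfrac38\ \Longrightarrow\ x\leq\tfrac{15}{38}.
\end{equation}
Finally,
\begin{equation}\label{eq:tangent}
x\leq\tfrac5{12}\ \Longrightarrow\ u(x)\geq5x-\tfrac85,
\quad\text{with strict inequality unless }x=\tfrac25.
\end{equation}
Indeed, the right side is negative for $x\leq5/18$, and otherwise we use
\eqref{eq:P2} and
\[
\frac x{5-10x}-\left(5x-\frac85\right)=\frac{2(5x-2)^2}{5-10x}.
\]

\section{Evaluation of the Sifted Sums}

\begin{proposition}\label{prop:sifted}
Let $g$ be the indicator function of the unit ideal, or let
$g=f_{\mathcal P}$ for a polytope $\mathcal P$ whose coordinates are at least
$1/11$. Put
\[
G(\fa)=\sum_{\fm\fb=\fa}g(\fm)\rho(\fb,\nu).
\]
Then $\Delta(G)=o(\cZ)$ in each of the following cases. Here
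$m=\ell(\fm)$ is the sum of the coordinates on $\mathcal P$.
\begin{enumerate}
\item[(i)] $m\leq1/2$ throughout, and $\nu\in(0,1/10)$ is fixed.
\item[(ii)] $5/12\leq m\leq29/50$ throughout, and $\nu=7/12-m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small. Order the prime ideals by norm, breaking ties
arbitrarily. Let $\rho(\fb,\fq)$ be the indicator of the condition that no
prime factor of $\fb$ precedes $\fq$. Buchstab's identities are
\[
\rho(\fb,\nu)=\rho(\fb,\delta)-
\sum_{\substack{\fq\mid\fb\\\delta\leq\ell(\fq)<\nu}}\rho(\fb/\fq,\fq),\qquad
\rho(\fb,\fq')=\rho(\fb,\delta)-
\sum_{\substack{\fq\mid\fb,\ \fq\prec\fq'\\\delta\leq\ell(\fq)}}
\rho(\fb/\fq,\fq).
\]
Apply them repeatedly, producing $\fq_1\succ\fq_2\succ\cdots$, and write
$q_i=\ell(\fq_i)$. We stop at the term $\rho(\fc,\fq_{r+1})$, where $r\geq0$
is the first index with $m+q_1+\dots+q_r\geq5/12$. This writes $G$ as a sum
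of two kinds of terms.

The terms of the first kind add up to
$\sum_{\fl\fb=\fa}c(\fl)\rho(\fb,\delta)$, where $\fl=\fm\fq_1\cdots\fq_s$
with $s\leq r$. Here $\rho(\fl,\delta)=1$ and $\ell(\fl)\leq29/50$, because
$5/12+1/10<29/50$. Also $c(\fl)\ll1$ uniformly in $\delta$, since $\fl$ has
$O(1)$ divisors that can serve as $\fm$, and $\fm$ determines the $\fq_i$.

We use the fundamental lemma of the sieve \cite[Lemma 6.8]{FI}, whose
combinatorial proof applies equally to ideals. It gives weights
$|\xi_\fd^\pm|\leq1$, supported on products $\fd$ of primes with
$\ell(\fp)<\delta$ and $\ell(\fd)\leq1/600$, such that
\[
\sum_{\fd\mid\fb}\xi^-_\fd\leq\rho(\fb,\delta)\leq\sum_{\fd\mid\fb}\xi^+_\fd,
\qquad
\sum_\fd\frac{\xi_\fd^\pm}{N(\fd)}
=\bigl(1+O(e^{-1/(600\delta)})\bigr)
\prod_{\ell(\fp)<\delta}\left(1-\frac1{N(\fp)}\right).
\]
The product is $O(1/(\delta\log X))$, and $\sum1/N(\fl)\ll1/\delta$. The
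ideal $\fl\fd$ determines $\fl$ and $\fd$, and
$\ell(\fl\fd)\leq7/12-1/600$. By Lemma \ref{lem:typeI}, the terms of the
first kind contribute $O(\delta^{-2}e^{-1/(600\delta)}\cZ)+o(\cZ)$ to
$\Delta(G)$.

The terms of the second kind count factorizations
$\fa=\fm\fq_1\cdots\fq_{r+1}\fc$. Here $\fc\neq(1)$ for large $X$. Factoring
$\fc$ into primes, we write these terms as a finite linear combination of
functions $f_\cR$ with transversal polytopes $\cR$. We claim that no point
in the closure of such an $\cR$ is exceptional. Suppose otherwise, take the
shares given by Proposition \ref{prop:shares}, and let $c$ be the sum of the
coordinates belonging to $\fc$. Thus $m+q_1+\dots+q_{r+1}+c=1$.

If $c\geq5/12$, then $c$ and $m+q_1+\dots+q_r$ both have share at least
$1/2$. This is impossible because $u(q_{r+1})>0$. In case (ii) we have $r=0$
and $c\geq1-m-\nu=5/12$, so that case is settled.

In case (i) assume that $c<5/12$, and note that every $q_i\leq\nu<1/10$. If
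$r=0$, then $5/12\leq m\leq1/2$, so $q_1>1/12$ and $c>2/5$. By
\eqref{eq:P1}, \eqref{eq:steps} and \eqref{eq:tangent},
\[
u(m)+u(q_1)+u(c)>\tfrac12+\tfrac1{10}+\tfrac25=1,
\]
a contradiction. If $r\geq1$, then $a=m+q_1+\dots+q_{r-1}\leq5/12$, and
\eqref{eq:tangent} gives
\[
u(a)+u(c)\geq\tfrac95-5(q_r+q_{r+1}).
\]
Every coordinate $q<1/10$ satisfies $u(q)>5q-2/5$. This is clear for
$q\leq2/25$. By \eqref{eq:steps}, we have $u(q)\geq1/12$ for
$2/25<q<1/12$, and $u(q)\geq1/10$ for $q\geq1/12$. Applying this to $q_r$
and $q_{r+1}$, we again find a total share greater than $1$.

The claim follows, and by Lemma \ref{lem:polytope} the terms of the second
kind contribute $o(\cZ)$. Letting $\delta\to0$ completes the proof.
\end{proof}

\section{The Exceptional Points}

Let $\mathcal E_j$ be the set of exceptional $\alpha\in\Sigma_j$ such that
$\alpha_1\geq\dots\geq\alpha_j>1/10$ and no coordinate equals $1/5$. For
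each $\alpha\in\mathcal E_j$ fix shares as in Proposition \ref{prop:shares}.
They satisfy
\begin{equation}\label{eq:tenth}
u_i>\tfrac1{10}.
\end{equation}
This follows from \eqref{eq:steps} if $\alpha_i\geq5/48$, and otherwise from
\eqref{eq:tangent} applied to $4\alpha_i$.

\begin{lemma}\label{lem:pair}
Let $y$ be a coordinate of $\alpha\in\mathcal E_j$, and let $x$ be a
combination. If $x+y\geq1/2$ and $u(x)+u(y)\leq1/2$, then $y\geq5/48$ and
$x\leq15/38$.
\end{lemma}

\begin{proof}
Since $u(x)<1/2$, we have $x<5/12$. If $y<5/48$, then \eqref{eq:tangent},
applied to $x$ and to $4y>2/5$, gives $u(x)+u(y)>5(x+y)-2\geq1/2$. Hence
$y\geq5/48$. Then $u(y)\geq1/8$ and $u(x)\leq3/8$, and \eqref{eq:inverse}
applies.
\end{proof}

Define four regions in the $(x,y)$-plane by
\begin{align*}
\cR_1&:\ y\leq x,\quad2x+y\leq1,\quad x+y\geq\tfrac7{12};&
\cR_2&:\ y\leq x\leq\tfrac5{18},\quad x+y\geq\tfrac12;\\
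\cR_3&:\ x\leq\tfrac5{13},\quad y\leq\tfrac5{24},\quad x+y\geq\tfrac12;&
\cR_4&:\ \tfrac5{13}\leq x\leq\tfrac{15}{38},\quad y\leq\tfrac5{36},
\quad x+y\geq\tfrac12.
\end{align*}
Let $\cT=\cT_1\cup\cT_2$, where $\cT_1$ and $\cT_2$ consist of the triples
with $\beta_1\geq\beta_2\geq\beta_3$ and $\beta_1+\beta_2+\beta_3\geq1/2$
that satisfy
\[
\cT_1:\ \beta_1\leq\tfrac5{26};\qquad
\cT_2:\ \beta_2\leq\tfrac5{38},\quad\beta_1+\beta_2\leq\tfrac{15}{38}.
\]
A \emph{triple of $\alpha$} consists of three coordinates with distinct
indices, written in decreasing order.

\begin{proposition}\label{prop:class}
\begin{enumerate}
\item[(a)] If $\alpha\in\mathcal E_3$ and $\alpha_1\leq1/2$, then
$(\alpha_2,\alpha_3)\in\cR_1\cup\cR_2\cup\cR_3\cup\cR_4$.
\item[(b)] A point of $\mathcal E_5$ has at most seven triples of sum at
least $1/2$ that lie outside $\cT$. A point of $\mathcal E_7$ has at most
five.
\item[(c)] The set $\mathcal E_9$ is empty.
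\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $(x,y)=(\alpha_2,\alpha_3)$. If $\alpha_1\leq5/12$, then
$(x,y)\in\cR_1$. Otherwise $u_1\geq1/2$, so $u_2+u_3\leq1/2\leq x+y$. If
$y\geq5/24$, then $u_2=u_3=1/4$ by \eqref{eq:steps}, and \eqref{eq:P3} gives
$x\leq5/18$. If $5/36\leq y<5/24$, then $u_2\leq1/3$, so $x\leq5/13$. If
$y<5/36$, then $x\leq15/38$ by Lemma \ref{lem:pair}.

(b) We first show that a triple $\beta$ of sum at least $1/2$ lies in $\cT$
if its shares $v_1,v_2,v_3$ have sum at most $1/2$. Lemma \ref{lem:pair}
gives $\beta_3\geq5/48$ and $\beta_1+\beta_2\leq15/38$. In particular every
$v_i\geq1/8$.

If $\beta_1\geq5/24$, then $v_1\geq1/4$, so $v_2=1/8$. Now
\eqref{eq:inverse} gives $3\beta_2\leq15/38$, and $\beta\in\cT_2$.

If $\beta_1<5/24$, then $\beta_2>7/48>5/36$, so $v_1,v_2\geq1/6$. Suppose
that $\beta_2+2\beta_3\leq5/12$. Apply \eqref{eq:tangent} to $2\beta_1$,
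$2\beta_2$ and $\beta_2+2\beta_3$, and add the results with weights $1/2$,
$1/4$ and $1/2$. Since $\beta_1\neq1/5$, this gives
\[
v_1+v_2+v_3>5(\beta_1+\beta_2+\beta_3)-2\geq\tfrac12,
\]
a contradiction. Hence $v_2+2v_3\geq1/2$ by \eqref{eq:P1}, and so
$v_3\geq v_1$. This forces $v_1=1/6$. Then $2\beta_1\leq5/13$ by
\eqref{eq:inverse}, and $\beta\in\cT_1$.

Consequently, if a triple of sum at least $1/2$ lies outside $\cT$, then the
complementary coordinates have share less than $1/2$, and hence sum less
than $5/12$. It remains to count the possible complements.

Let $j=5$. We claim that at least three of the ten pairs have sum at least
$5/12$. If not, then $\alpha_1+\alpha_4<5/12$ and $\alpha_2+\alpha_3<5/12$.
So each of the pairs $\{1,4\},\{4,2\},\{2,3\},\{3,5\},\{5,1\}$ has sum less
than $5/12$. Adding \eqref{eq:tangent} over these pairs gives
$2\sum u_i\geq10-8=2$. The inequality is strict unless all five pairs have
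sum $2/5$, which would make every $\alpha_i$ equal to $1/5$. This
contradiction proves the claim.

Let $j=7$. Suppose that a quadruple containing the index $1$ or $2$ has sum
less than $5/12$. Then $\alpha_2+\alpha_5+\alpha_6+\alpha_7<5/12$, so
$\alpha_2<7/60$ and $\alpha_1>1-5/12-14/60=7/20$. Hence
$\alpha_1+\alpha_7>5/12$ and $u_1+u_7\geq1/2$. By \eqref{eq:tenth} the other
five shares have sum greater than $1/2$, which is impossible. So the
complement is one of the five quadruples in $\{3,\dots,7\}$.

(c) The four largest coordinates have sum at least $4/9>5/12$, and so have
share at least $1/2$. By \eqref{eq:tenth} the other five have share greater
than $1/2$.
\end{proof}

\section{The Main Decomposition}

Fix a small $\eta>0$, put $\nu_0=1/10-\eta$, and define
\[
H(\fa)=\rho(\fa,\nu_0)\sum_{\substack{\fd\mid\fa\\\ell(\fd)\leq1/2}}\mu(\fd)
=\sum_{\substack{\fm\fb=\fa\\\ell(\fm)\leq1/2}}
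\mu(\fm)\rho(\fm,\nu_0)\rho(\fb,\nu_0).
\]
On ideals of norm at most $X$ we have $|H|\leq2^{11}$. Proposition
\ref{prop:sifted}(i) gives
\begin{equation}\label{eq:H}
\Delta(H)=o(\cZ).
\end{equation}

Consider the ideals $\fa$ with squarefree norm, $\rho(\fa,\nu_0)=1$ and
$\Phi(N(\fa)/X)\neq0$. Call such an ideal \emph{thin} if it has a divisor
$\fm$ with
\[
\ell(\fm)\in\left[\tfrac1{10}-\eta,\tfrac1{10}+\eta\right]\cup
\left[\tfrac15-\eta,\tfrac15+\eta\right]\cup\left[\tfrac12-\eta,\tfrac12\right],
\]
and \emph{ordinary} otherwise. The indicator of the thin ideals is at most
$\sum_{\fm\fb=\fa}\rho(\fm,\frac1{11})\rho(\fb,\frac1{11})$, with $\fm$ in
these ranges. By Proposition \ref{prop:sifted}(i) and \eqref{eq:pnt}, thin
ideals contribute $O(\eta\cZ)+o(\cZ)$ to both $\cS(H)$ and $\cM(H)$. Here
and below, the constants in $O(\eta)$ are absolute.

An ordinary ideal is a product of $j\leq9$ primes. Its \emph{type} is
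$\alpha=(\ell(\fp_1),\dots,\ell(\fp_j))$, in decreasing order. For large
$X$, one of any two complementary divisors has $\ell<1/2-\eta$ and the other
has $\ell>1/2+\eta/2$. We pair complementary divisors in the definition of
$H$. This shows that $H=0$ for even $j$, and $H=1$ for $j=1$. Also $H=0$ if
$j>1$ and $\alpha_1>1/2$. If $\alpha_1<1/2$ and $t$ is the number of triples
of $\alpha$ with sum greater than $1/2$, then
\begin{equation}\label{eq:values}
H=-2\quad(j=3),\qquad H=2t-14\quad(j=5),\qquad H=2t-20\quad(j=7).
\end{equation}
For $j=7$ we have used that no pair has sum greater than $1/2$. For $j=5$,
any two pairs of sum greater than $1/2$ intersect, so there are at most four
such pairs and $t\geq6$. Thus $H\geq-2$ in this case. Moreover, $H<0$ only
if these pairs are $\{1,2\},\dots,\{1,5\}$, and then
$\alpha_2+\alpha_3+\alpha_4<1/2$.

For $j\geq3$ the types of ordinary ideals are described by finitely many
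disjoint transversal polytopes, on each of which $H$ is constant. The
exceptional points in their closures form a compact subset of
$\mathcal E_j$. Cover this set by finitely many open cubes of side $\eta/10$
centred at its points. Call an ordinary ideal \emph{critical} if $j$ is odd,
$j\geq3$, and its type lies in one of these cubes. By Proposition
\ref{prop:class}(c), a critical ideal has $j\in\{3,5,7\}$.

Let $H_c$ be the restriction of $H$ to the critical ideals. By Lemma
\ref{lem:polytope}, the remaining composite ordinary ideals contribute
$o(\cZ)$ to $\Delta(H)$. Hence \eqref{eq:H} gives
\begin{equation}\label{eq:decomp}
\cS(\one_{\mathbb P})=\cZ+\cM(H_c)-\cS(H_c)+O(\eta\cZ)+o(\cZ).
\end{equation}

Let $\cT^\eta$ be the set of strictly decreasing triples within distance
$\eta$ of $\cT$ in the maximum norm, and put
\[
\tau(\fa)=\sum_{\fm\fb=\fa}f_{\cT^\eta}(\fm)\,
\rho\left(\fb,\tfrac7{12}-\ell(\fm)\right).
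\]
On $\cT^\eta$ the sum of the coordinates lies in
$[\frac12-3\eta,\frac{15}{26}+3\eta]\subset[\frac5{12},\frac{29}{50}]$. So
$\Delta(\tau)=o(\cZ)$ by Proposition \ref{prop:sifted}(ii).

\begin{proposition}\label{prop:decomp}
Put $(L)=\cM(\max(0,-H_c))$ and $(U)=2\cM(\tau)$. Then
\[
\cS(\one_{\mathbb P})\geq\cZ-(L)-(U)+O(\eta\cZ)+o(\cZ).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:decomp} it suffices to show that $H_c\leq2\tau$. Only critical
ideals with $j=5$ or $j=7$ and $\alpha_1<1/2$ need attention. The type
$\alpha$ is within $\eta/20$ of a point $\alpha^0\in\mathcal E_j$. Each of
the $t$ triples in \eqref{eq:values} has sum greater than $1/2+\eta/2$, so
the corresponding triple of $\alpha^0$ has sum greater than $1/2$. By
Proposition \ref{prop:class}(b), at least $t-7$ of these triples of $\alpha$
lie in $\cT^\eta$. Each contributes $1$ to $\tau(\fa)$, because
$7/12-\ell(\fm)<1/10$. Thus $H\leq2(t-7)\leq2\tau$.
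\end{proof}

\section{Evaluation of $(L)$ and $(U)$}

The function $1/(\alpha_1\cdots\alpha_j)$ is convex. Its integral over a
simplex is therefore at most the volume times the mean of its values at the
vertices, and its maximum on a polytope is attained at a vertex.

\subsection{The term $(L)$}

By \eqref{eq:pnt}, \eqref{eq:values} and Proposition \ref{prop:class}(a),
\[
(L)\leq\bigl(2\mathcal I_3+2\mathcal I_5+20\mathcal I_7+O(\eta)+o(1)\bigr)\cZ,
\]
where $\mathcal I_j$ is the integral in \eqref{eq:pnt} over the region
described below.

For $\mathcal I_3$ we integrate $1/(xy(1-x-y))$ over
$\cR_1\cup\dots\cup\cR_4$. The first three regions are triangles, with the
following data. Decimals are rounded up.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
&\text{vertices}&\text{area}&\text{values}&\text{bound}\\\hline
\cR_1&(\frac13,\frac13),\ (\frac7{24},\frac7{24}),\ (\frac5{12},\frac16)
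&\frac1{192}&27,\ 28.22,\ 34.56&0.156\\
\cR_2&(\frac14,\frac14),\ (\frac5{18},\frac5{18}),\ (\frac5{18},\frac29)
&\frac1{1296}&32,\ 29.16,\ 32.4&0.025\\
\cR_3&(\frac7{24},\frac5{24}),\ (\frac5{13},\frac5{24}),\ (\frac5{13},\frac3{26})
&\frac12(\frac{29}{312})^2&32.92,\ 30.66,\ 45.07&0.157
\end{array}
\]
The trapezium $\cR_4$ has area
$\frac12\cdot\frac5{494}(\frac{11}{468}+\frac{23}{684})<0.00029$. The
integrand is largest on it at $(\frac{15}{38},\frac2{19})$, where it is less
than $48.2$. So $\cR_4$ contributes less than $0.014$, and
$\mathcal I_3<0.352$.

For $\mathcal I_5$ we integrate over
$\alpha_2\geq\dots\geq\alpha_5\geq1/10$ and
$\alpha_2+\alpha_3+\alpha_4\leq1/2$. This is a simplex of volume $1/270000$,
with vertices
\[
(\tfrac1{10},\tfrac1{10},\tfrac1{10},\tfrac1{10}),\quad
(\tfrac3{10},\tfrac1{10},\tfrac1{10},\tfrac1{10}),\quad
(\tfrac15,\tfrac15,\tfrac1{10},\tfrac1{10}),\quad
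(\tfrac16,\tfrac16,\tfrac16,\tfrac1{10}),\quad
(\tfrac16,\tfrac16,\tfrac16,\tfrac16).
\]
The values there are at most $16667$, $8334$, $6250$, $5400$ and $3888$.
Hence $\mathcal I_5<0.031$.

For $\mathcal I_7$ we integrate over all decreasing $\alpha\in\Sigma_7$ with
$\alpha_7\geq1/10$. The volume is $0.3^6/(6!\,7!)$ and the integrand is at
most $2.5\cdot10^6$, so $\mathcal I_7<0.00051$. Therefore
\begin{equation}\label{eq:L}
(L)\leq\bigl(0.777+O(\eta)+o(1)\bigr)\cZ.
\end{equation}

\subsection{The term $(U)$}

Let $\omega$ be Buchstab's function. By the prime ideal theorem, the number
of $\fb$ with $N(\fb)\leq y$ and $\rho(\fb,\nu)=1$ is asymptotic to
$\omega(s)y/(\nu\log X)$, where $s=\log y/(\nu\log X)$, uniformly for $\nu$
and $s$ in compact subsets of $(0,\infty)$ and $(1,\infty)$. In our range
$s>2$, and then $\omega(s)<4/7$; see \cite[Chapter 1]{Harman}. Thus
\[
(U)\leq\left(\tfrac87(\mathcal J_1+\mathcal J_2)+O(\eta)+o(1)\right)\cZ,\qquad
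\mathcal J_i=\int_{\cT_i}\frac{\dd\beta_1\,\dd\beta_2\,\dd\beta_3}
{\beta_1\beta_2\beta_3\,(\frac7{12}-\beta_1-\beta_2-\beta_3)}.
\]

The vertices of $26\cT_1$ are $(5,5,5)$, $(5,5,3)$, $(5,4,4)$ and
$(\frac{13}3,\frac{13}3,\frac{13}3)$, so $\beta_1\beta_2\beta_3\geq75/26^3$
on $\cT_1$. Put $S=\frac{15}{26}-\sum\beta_i\in[0,\frac1{13}]$. The volume
element is $S^2\,\dd S/12$, and $\frac7{12}-\sum\beta_i>S$. Hence
\[
\mathcal J_1\leq\frac{26^3}{75}\int_0^{1/13}\frac S{12}\,\dd S
=\frac{13}{225}<0.058.
\]
The simplex $38\cT_2$ has vertices $(10,5,5)$, $(9,5,5)$, $(10,5,4)$ and
$(11,4,4)$, and volume $1/6$. So $\beta_1\beta_2\beta_3\geq176/38^3$ and
$\frac7{12}-\sum\beta_i\geq\frac{13}{228}$ on $\cT_2$. Hence
\[
\mathcal J_2\leq\frac1{6\cdot176}\cdot\frac{228}{13}<0.017.
\]
It follows that
\begin{equation}\label{eq:U}
(U)\leq\bigl(0.086+O(\eta)+o(1)\bigr)\cZ.
\end{equation}

\subsection{Combining the estimates}

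Proposition \ref{prop:decomp}, \eqref{eq:L} and \eqref{eq:U} give
\[
\cS(\one_{\mathbb P})\geq\bigl(0.137+O(\eta)+o(1)\bigr)\cZ.
\]
Taking $\eta$ small enough proves \eqref{eq:goal}, and with it Theorem
\ref{thm:main}. \qed

\section{A Conjecture on Large Values}

Nothing in this section is used above. The largest losses come from $\cR_1$
and $\cR_3$. The region $\cR_1$ contains the products of three primes of
equal size, and so reflects the unknown third moment of $L(s,\lambda^k)$.
The size of $\cR_3$ is governed by the constant $5/13$ in
\eqref{eq:inverse}. Theorem \ref{thm:lv} does not improve that constant,
because the exponent of $U$ in its first term tends to $3$ as $r$ grows. The
exact analogue of Huxley's large values theorem would replace $5/13$ by
$1/3$.

\begin{conjecture}
Under the hypotheses of Lemma \ref{lem:classical},
\[
R\ll_\epsilon(MT)^\epsilon\left(U^2+\frac T{M^2}\,U^6\right).
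\]
\end{conjecture}

For polynomials over primes with $T^{1/2}\leq M\leq T$, the case $r=2$ of
Theorem \ref{thm:lv} has the conjectured second term. The remaining problem
is to replace its first term $(T/M)^{1/3}U^{8/3}$ by $U^2$.

\end{document}
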